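\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theoremc}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\mult}{\mathrm{mult}}

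\title{Perturbative AKSZ Theories on Manifolds With Corners:\\
Master Equation, Gluing and Corner Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the perturbative BV-BFV quantization of AKSZ theories with linear target on manifolds with corners, in every dimension $d\ge2$ and for corners of every codimension. This covers $BF$ theory, Chern-Simons theory, unimodular Poisson sigma models and 2D Yang-Mills theory. We prove the modified quantum master equation and a gluing theorem. If a manifold is cut along any system of transversal hypersurfaces, its partition function is recovered from those of the pieces, computed in arbitrary gauges, by the Fourier pairing with local corrections on the strata. For anomaly-free boundary conditions, corners carry algebras and the boundary complexes are glued by tensor product over them. For surfaces these algebras are Kontsevich's deformation quantizations, as Iraso and Mnev predicted.
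\end{abstract}

\section{Introduction}

The subject of this paper is cutting and gluing, with corners allowed, for the perturbative path integral of the AKSZ action \cite{AKSZ}
\begin{equation}\label{action}
 \mathcal S=\int_M\langle \mathsf B,\dd\mathsf A\rangle+\Theta(\mathsf A,\mathsf B).
\end{equation}
Here $M$ is a compact oriented manifold of dimension $d\ge2$. The target is a finite-dimensional graded vector space with Darboux coordinates $\alpha^a,\beta_a$, where $|\alpha^a|+|\beta_a|=d-1$. We put $\cO=\bC[\alpha,\beta]$. The fields $\mathsf A,\mathsf B$ are non-homogeneous forms substituted for $\alpha,\beta$. The interaction $\Theta$ is a power series without constant term in a coupling constant $\varepsilon$. Its coefficients are $\cO$-valued forms on $M$ of total degree $d$, and we assume
\begin{equation}\label{CME}
 \dd\Theta=0,\qquad\{\Theta,\Theta\}=0,\qquad
 \sum_a\frac{\partial^2\Theta}{\partial\beta_a\,\partial\alpha^a}=0\quad\text{if $d$ is even}.
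\end{equation}
The choice $\Theta=\frac\varepsilon2\langle\beta,[\alpha,\alpha]\rangle$ gives $BF$ theory for a unimodular Lie algebra. For $d=2$, adding $\frac\varepsilon2\mu\,(\beta,\beta)$, with $\mu$ an area form, gives Yang-Mills theory. A unimodular polynomial Poisson structure gives a Poisson sigma model. Over $\bC$, every graded symplectic vector space has Darboux coordinates after adding at most one free field. So Chern-Simons theory for any quadratic Lie algebra is covered too.

Cattaneo, Mnev and Reshetikhin \cite{CMR} quantized \eqref{action} on manifolds with boundary and glued along closed hypersurfaces. To reduce a manifold to small pieces one needs corners. Iraso and Mnev \cite{IM} introduced them for 2D Yang-Mills theory and derived the Migdal-Witten formula. They also described what should happen in general \cite[\S4.2]{IM}: a corner should carry the deformation quantization of its phase space, boundaries should be glued by tensor product over this algebra, and all structure maps should come from Feynman diagrams.

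This general theory has remained open, see \cite[\S1.2]{CCFL}. For the Poisson sigma model, the master equation with corners is treated in \cite{CMW}. Sewing along intervals is studied in \cite{Mos}, where the comparison of the sewn state with the directly computed one is left as an additional input. Local Feynman integrals at a corner appear in \cite{CFFR,Zeng}, and the classical theory is known to be fully extended \cite{CHS}.

Our goal is the quantum theory for all actions \eqref{action}, to all orders. There are two obstacles.

\medskip
\textbf{The glued propagator has a defect.} Pairing the states of the pieces amounts to using the convolution of their propagators \cite{CMR}. This convolution allows propagation across a cut in one direction only. Its singularity on the cut is therefore not that of a propagator on $M$. Feynman graphs can collapse onto the cut and its corners, and the usual proof of gauge independence does not apply. We show that the possible singularities are cocycles in a resolution of the constant sheaf. Hence any two are joined by a path that can be chosen locally. Parallel transport along this path produces corrections that cancel the defect.

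\medskip
\textbf{Convolution destroys smoothness.} On a compactified configuration space, a convolution may contain terms such as $r\log r$. We use a class of forms that is closed under convolution and satisfies Stokes' theorem. This lets us glue along many cuts in succession.

\subsection{States on manifolds with corners}

A \emph{polarized manifold} is a compact oriented manifold with corners whose boundary hypersurfaces are embedded and marked as $\bA$-faces or $\bB$-faces. Faces of either kind may meet in any way. On an $\bA$-face the field $\mathsf A$ is prescribed and local observables are polynomials in $\beta$. On a $\bB$-face the roles are exchanged.

We will define a complex $(\cC(\partial M),\bD)$ of integrated products of boundary observables. Its dual is the space of states, and the BFV operator $\Omega$ is the transpose of $-\hbar\bD$. A \emph{gauge} consists of a propagator and representatives for the zero modes. The leading singularity of the propagator is its \emph{local datum}. We write $\cV$ for the space of zero modes and $\Delta$ for its BV Laplacian.

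We write $Z\sim Z'$ if two states are joined by a path of solutions of the master equation that have WKB form (Definition~\ref{equiv}). Then $Z-Z'$ is exact. For closed $M$, the effective actions differ by a canonical transformation, as in \cite{CM}. The WKB condition matters: the cohomology of $\Delta$ on polynomials is one-dimensional, so equality modulo exact terms alone would say little.

\begin{theoremc}\label{T1}
Every polarized manifold has a gauge. A gauge determines a partition function $Z_M\colon\cC(\partial M)\to\Fun(\cV)$, given by absolutely convergent Feynman integrals, and
\[
 \Omega^2=0,\qquad(\hbar^2\Delta+\Omega)Z_M=0 .
\]
The operator $\Omega$ depends on the gauge only through its local datum over $\partial M$. For any two gauges, $Z_M\sim Z'_M\circ T$. Here $T$ is an isomorphism of boundary complexes that depends only on the two local data near $\partial M$.
\end{theoremc}

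\subsection{Cutting into small pieces}

Cut $M$ along hypersurfaces $N_j=\{t_j=0\}$, $j=1,\dots,m$, in general position with each other and with the boundary. The \emph{chambers} $M_\sigma$, $\sigma\in\{\pm\}^m$, are the closed regions where the $t_j$ have given signs. We make $N_j$ an $\bA$-face on its negative side and a $\bB$-face on its positive side. The \emph{skeleton} is $\Gamma=\partial M\cup\bigcup_jN_j$.

Observables inserted on $\Gamma$ can be evaluated using only the states of the chambers. At each insertion point, hand $\alpha$ to the adjacent chamber on the positive side of all cuts through the point, and $\beta$ to the one on the negative side. Then multiply the boundary correlators of the chambers and integrate. We denote the result by $\langle\bigotimes_\sigma Z_{M_\sigma},-\rangle$. Put $\tau=\sum_j\int_{N_j}\langle\beta,\alpha\rangle$. Inserting $\ee^{\tau/\hbar}$ gives the Wick expansion of the usual gluing integral
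\[
 \int\mathfrak D\bA\,\mathfrak D\bB\;Z_-(\bA)\,\ee^{-\frac1\hbar\int\langle\bB,\bA\rangle}\,Z_+(\bB).
\]
Let $\cP$ be the normalized BV pushforward from the zero modes of the chambers to those of $M$. Our main result is the following.

\begin{theoremc}\label{T2}
Choose gauges on $M$ and on all chambers, independently of each other. There is a map $\cG\colon\cC(\partial M)\to\cC(\Gamma)$ such that
\begin{equation}\label{gluing}
 Z_M\ \sim\ \cP\Big\langle\bigotimes_\sigma Z_{M_\sigma},\ \ee^{\tau/\hbar}\,\cG(-)\Big\rangle .
\end{equation}
The map $\cG$ depends only on the germs along $\Gamma$ of the geometry, the interaction and the local data. It takes exponentials of local sources to exponentials of local sources. In particular, for closed $M$,
\[
 Z_M\ \sim\ \cP\Big\langle\bigotimes_\sigma Z_{M_\sigma},\ \exp\frac1\hbar\Big(\tau+\sum_{S\subset\Gamma}\int_S\lambda_S\Big)\Big\rangle .
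\]
Here $S$ runs over the strata of the skeleton. Each $\lambda_S$ is an $\cO$-valued form on $S$ that is divisible by $\varepsilon$ and has no negative powers of $\hbar$.
\end{theoremc}

Embed $M$ in a Euclidean space and cut by a fine generic grid. The chambers are then as small as we please. Thus, for example, the Chern-Simons effective action of a closed $3$-manifold can be assembled from the states of arbitrarily small pieces.

\subsection{Algebras for corners}

Let $1\in\cC(\partial M)$ be the empty product. We call the boundary condition \emph{anomaly-free} if $\bD1=0$. This is the quantum form of the requirement that $\Theta$ vanish on the boundary Lagrangians.

\begin{theoremc}\label{T3}
(a) If the boundary condition is anomaly-free, $U\mapsto\cC(U)$ is a constructible factorization algebra on $\partial M$. Suppose that a hypersurface $\gamma$, transversal to the strata, divides $\partial M$ into $Y_-$ and $Y_+$. Then $\cA_\gamma=\cC(\gamma\times\bR)$ is an associative algebra up to homotopy, and
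\begin{equation}\label{tensor}
 \cC(\partial M)\simeq\cC(Y_-)\otimes^{L}_{\cA_\gamma}\cC(Y_+).
\end{equation}
A closed $(d-k)$-manifold $\gamma$ with a neighbourhood $\gamma\times\bR^{k-1}$ inside a face carries an $E_{k-1}$-algebra. At $\varepsilon=0$, its cohomology is the polynomial algebra on the zero modes on $\gamma$ of the field that is not prescribed. These statements hold modulo $\varepsilon^n$ for every $n$.

(b) Let $d=2$ and suppose that $\Theta$ has no $1$-form component. No assumption on anomalies is made. For a metric that is flat near the boundary, with straight arcs and right angles, there is a local datum with the following properties. Each arc carries Kontsevich's (possibly curved) $A_\infty$ quantization of $\Theta$, on $\bC[\beta]$ for an $\bA$-arc and on $\bC[\alpha]$ for a $\bB$-arc. Each junction of two arcs carries an $A_\infty$ bimodule. The complex of a boundary circle with corners is quasi-isomorphic to the cyclic bar construction of these algebras and bimodules.
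\end{theoremc}

For 2D Yang-Mills theory the two algebras in (b) are the enveloping algebra and the Chevalley-Eilenberg algebra. These are the corner algebras found in \cite{IM}.

\begin{remark}
All statements are formal in $\varepsilon$ and concern the expansion around the zero field. Partition functions are divided by the free one, so torsion factors are omitted. We do not integrate over zero modes non-perturbatively, as is done in \cite{IM}. We also do not assemble the gluing maps into a functor on an $(\infty,d)$-category of bordisms.
\end{remark}

\begin{remark}
Configuration space integrals and their vanishing lemmas go back to \cite{AS,K1,BC,K2}. The convolution formula for propagators is from \cite{CMR}, and it is used with corners in \cite{IM}. Our complex of chains is a de Rham version of configuration spaces with summable labels \cite{Sal}; see \cite{Mar} for a related treatment of closed manifolds and \cite{CILW} for graph models with boundary. The forms we use are modelled on \cite{Mel,Joyce}.
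\end{remark}

\subsection{Plan of the paper}

Section~\ref{background} describes configuration spaces and forms on them. Section~\ref{propagators} constructs gauges and paths between them. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{states}, \ref{secgluing} and \ref{corners}. Three technical proofs are given in the appendices.

\subsection{Notations}

\begin{center}
\begin{tabular}{l|l|l}
Notation&Meaning&Introduced in\\\hline
$C(\bS)$&Compactified configuration space&Section~\ref{config}\\
$\cE_\bA$, $\cE_\bB$&Regular forms with boundary conditions&Section~\ref{kernels}\\
$\eta$, $\theta$, $\kappa$&Propagator, tadpole, local datum&Section~\ref{gauges}\\
$\nabla$, $W$&Free differential and free correlator&Section~\ref{free}\\
$\bD$, $Z$&Interacting differential and partition function&Section~\ref{interaction}
\end{tabular}
\end{center}

\section{Background: configuration spaces and tame forms}\label{background}

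\subsection{Conventions}

We work over $\bC[\hbar^{\pm1}][[\varepsilon]]$ and complete all modules in $\varepsilon$. Factors of $\mathrm i$ are absorbed in $\hbar$. Signs follow the Koszul rule. A form that is to be integrated over an $n$-dimensional space is twisted by the orientation line and shifted down in degree by $n$.

On tensor powers of $\cO$ we have the graded commuting operators
\[
 D_{ij}=\hbar\sum_a\frac{\partial}{\partial\beta_{j,a}}\frac{\partial}{\partial\alpha_i^a}
\]
of degree $1-d$, where $i,j$ number the factors. On $\cO$ itself we write $D=D_{11}$. The Poisson bracket is, up to normalization, multiplication composed with $D_{12}+(-1)^dD_{21}$.

We fix a metric and a global angular form $\omega$ on the unit sphere bundle of $M$. It has fibre integral $1$ and parity $(-1)^d$ under the antipodal map, and $\dd\omega=-E$ for a form $E$ on $M$. By parity, $E=0$ for odd $d$. For $d=2$ we take the Levi-Civita connection form divided by $2\pi$. Chambers carry the restriction of $\omega$.

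\subsection{Configuration spaces}\label{config}

From now on $M$ is a polarized manifold with cuts $t_1,\dots,t_m$, where $m=0$ is allowed. General position means that, at each point, those $t_j$ and boundary defining functions that vanish there have independent differentials. Prescribe a sign $+,0,-$ for each of these functions. The closure of a connected component of the resulting set is a \emph{stratum}. It is a compact manifold with corners. Strata of dimension $d$ are \emph{top strata}, and the others make up $\Gamma$.

Let $\bS=(S_i)$ be a finite family of strata. A \emph{cluster} is a pair $(J,U)$, where $J$ is a nonempty set of indices and $U$ is a stratum contained in $S_i$ for all $i\in J$. The pairs $(\{i\},S_i)$ are excluded. Starting from $\prod S_i$, perform the real blow-up of the loci where the points of $J$ coincide and lie in $U$, in order of increasing dimension. The result $C(\bS)$ is a standard wonderful model \cite{AS,K2,Gai}. We use three of its properties.

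\begin{itemize}
\item[(C1)] $C(\bS)$ is a compact manifold with corners. Its interior is the space of distinct points $x_i\in\operatorname{int}S_i$. Boundary hypersurfaces are indexed by clusters, and faces by nested collections of clusters; some may be empty. The hypersurface $(J,U)$ is a fibre bundle over $C(\bS/J)$, where the points of $J$ are replaced by one point on $U$. The open fibre over $x$ consists of configurations in the tangent cones of the $S_i$, $i\in J$, modulo dilations and translations by $T_xU$. Its dimension is
\begin{equation}\label{fibredim}
 \sum_{i\in J}\dim S_i-\dim U-1 .
\end{equation}
\item[(C2)] The map that forgets a point is locally a coordinate projection, possibly composed with one map $(r_1,r_2)\mapsto r_1r_2$ of boundary coordinates.
\item[(C3)] Erasing the cuts induces $b$-maps of configuration spaces. A \emph{$b$-map} pulls each boundary defining function back to a monomial in boundary defining functions times a positive function.
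\end{itemize}

These can be read off from the usual charts, which have one scale coordinate for each cluster of a nested collection and further coordinates for the shapes. For (C2), forgetting $z$ is a submersion on shapes. It multiplies two scales exactly when both $(J,U)$ and $(J\cup\{z\},U)$ are in the collection. By nestedness there is at most one such pair.

\subsection{Tame forms}

Let $X$ be a manifold with corners. In a chart with boundary coordinates $r_a\ge0$ and interior coordinates $y_b$, put $u_a=-\log r_a$.

\begin{definition}
A smooth form $\phi$ on the interior of $X$ is \emph{tame} if, near each point of $X$, it satisfies two conditions in the frame $\dd u_a,\dd y_b$. First, its coefficients are bounded, with all derivatives in $u,y$. Second, for some $c>0$ and each $a$, the coefficients of $\iota_{\partial/\partial u_a}\phi$ and of $\partial\phi/\partial u_a$ are $O(\ee^{-cu_a})$, with all derivatives.
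\end{definition}

\begin{lemma}\label{tame}
(i) Tame forms make up a dg algebra that contains the smooth forms and is stable under pullback by $b$-maps. They have tame restrictions to faces. On a compact $X$ they are integrable and satisfy Stokes' theorem.

(ii) Let $Y$ be a union of boundary hypersurfaces. Compatible tame forms on $Y$ extend to $X$. The tame forms that vanish on $Y$ are a fine resolution of the constant sheaf on $X\setminus Y$, extended by zero.

(iii) Fibre integration along a proper fibre bundle, or along a proper map with the local form in (C2), preserves tameness. The restriction of the result to a hypersurface is the sum of the fibre integrals over the hypersurfaces lying above it.
\end{lemma}

The proof is in Appendix~\ref{apptame}.

\section{Propagators on manifolds with corners}\label{propagators}

\subsection{Regular forms and kernels}\label{kernels}

A \emph{regular form} on $M$ is a family of tame forms $\phi_S$ on the one-point spaces $C(S)$, such that $\phi_S$ restricts on the hypersurface over $U\subset S$ to the pullback of $\phi_U$. Smooth forms are regular. Let $\cE_\bA$ and $\cE_\bB$ be the complexes of regular forms that vanish on the $\bA$-faces and on the $\bB$-faces, respectively.

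A \emph{kernel} $\eta(x,y)$ is a family of tame forms on the spaces $C(S,T)$ with two properties. It vanishes if $S$ lies in an $\bA$-face or $T$ lies in a $\bB$-face. It is also regular in each variable: on a one-point hypersurface it is the pullback of the member of the family that lives on the base. We write $\eta|$ for the restriction to the two-point hypersurfaces and call it the \emph{diagonal part}. A kernel is \emph{regular} if $\eta|$ is the pullback of a regular form. By the boundary conditions, this form vanishes on $\partial M$.

Integration over $y$ in the top strata turns a kernel into an operator. We normalize signs so that, away from the diagonal, $\dd$ on kernels corresponds to the commutator with $\dd$. A kernel of degree $d-1$ maps regular forms to $\cE_\bA$. Indeed, apply Lemma~\ref{tame}(iii) as $x$ tends to a stratum $U$. The hypersurface $(\{x\},U)$ gives the required pullback. The hypersurface $(\{x,y\},U)$ gives zero, because the fibre in $y$ has dimension $d$. The same holds for a regular kernel of any degree, since its diagonal part is a pullback.

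\subsection{Gauges}\label{gauges}

\begin{definition}
A \emph{local datum} is the diagonal part $\kappa$ of a kernel of degree $d-1$, subject to two conditions. First, $\dd\kappa=-\nu$ for a regular form $\nu$. Second, $\kappa=\omega+\vartheta$ over each top stratum $S$, with $\vartheta$ a tame form on $C(S)$.
\end{definition}

\begin{definition}
A \emph{gauge} consists of:
\begin{itemize}
\item a finite-dimensional complex $H$ and a quasi-isomorphism $i\colon H\to\cE_\bA$;
\item a chain map $p\colon\cE_\bA\to H$, given by integration against forms in $\cE_\bB$;
\item a kernel $\eta$ of degree $d-1$, a local datum $\kappa$ and a regular form $\theta$.
\end{itemize}
Writing $\Pi$ for the kernel of $ip$, we require
\begin{equation}\label{gaugeeq}
 \dd\eta=-\Pi,\qquad\eta|=\kappa+\theta .
\end{equation}
The gauge is \emph{minimal} if $H$ has zero differential. In that case we identify $H$ with the cohomology of $\cE_\bA$.
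\end{definition}

The gauges in the Introduction are minimal. The forms $\theta$ and $\nu$ vanish on $\partial M$, and \eqref{gaugeeq} gives $\nu=\dd\theta+\Pi|$. Let $K$ be the operator of $\eta$. Given the second equation in \eqref{gaugeeq}, Stokes' theorem makes the first equivalent to
\begin{equation}\label{homotopy}
 \dd K+K\dd=1-ip\quad\text{on }\cE_\bA .
\end{equation}
The sphere around $x$ contributes the identity. The two sides of a cut cancel, and the faces of $M$ contribute zero by the boundary conditions. The hypersurfaces over smaller strata contribute zero by dimension.

Let $\chi_k\in\cE_\bA$ and $\chi^k\in\cE_\bB$ represent $i$ and $p$ in a basis of $H$. The residual fields are $\mathsf a^a=\sum\chi_kz^{k,a}$ and $\mathsf b_a=\sum\chi^kz^+_{k,a}$, and $\Fun(\cV)$ is the algebra of polynomials in $z,z^+$. The differential of $H$ induces a differential $\delta$ on it, with $(\dd+\delta)\mathsf a=(\dd+\delta)\mathsf b=0$. Let $\mathrm{ev}$ substitute $\mathsf a(x_i),\mathsf b(x_i)$ for $\alpha_i,\beta_i$. The BV Laplacian is normalized by
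\begin{equation}\label{laplace}
 \hbar\Delta\circ\mathrm{ev}=\mathrm{ev}\circ\sum_{i,j}\Pi(x_i,x_j)D_{ij}.
\end{equation}

A \emph{path} of local data, or of minimal gauges, is the same structure with all forms defined on the product with a line $\bR_s$ and with $\dd$ the total differential. In particular $\chi_k$ and $\chi^k$ are closed on $M\times\bR$.

\subsection{Existence and connectedness}

\begin{proposition}\label{localdata}
(i) The complexes $\cE_\bA$ and $\cE_\bB$ compute the cohomology of $M$ relative to the $\bA$-faces and to the $\bB$-faces. Regular kernels compute the tensor product of the two.

(ii) Local data exist. Any two satisfy $\kappa_1-\kappa_0=\dd\rho+\xi$. Here $\xi$ is a regular form, and $\rho$ is the diagonal part of a kernel and is a pullback from the base over the top strata. Thus they are joined by the path
\begin{equation}\label{path}
 \kappa(s)=\kappa_0+\dd(s\rho)+s\xi .
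\end{equation}
The same holds over any open subset of $M$. If $(\rho,\xi)$ has been chosen near a closed subset, it can be kept unchanged near that subset.
\end{proposition}

The proof is in Appendix~\ref{applocal}.

\begin{proposition}\label{connect}
Every local datum belongs to a minimal gauge. Any two minimal gauges with local data $\kappa_0,\kappa_1$ are joined by a path of minimal gauges with local datum \eqref{path}.
\end{proposition}

\begin{proof}
By Proposition~\ref{localdata}(i) and Poincar\'e-Lefschetz duality, the cohomology of regular kernels is $\operatorname{End}(H)$, via their action as operators. Choose dual closed representatives $\chi_k,\chi^k$, and a kernel $\tilde\kappa$ with diagonal part $\kappa$. The kernel $-\dd\tilde\kappa$ is regular and, by Stokes' theorem, acts as the identity on cohomology. Hence $-\dd\tilde\kappa-\Pi=\dd\zeta$ with $\zeta$ regular. Take $\eta=\tilde\kappa+\zeta$ and $\theta=\zeta|$.

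Now take two minimal gauges. Join their representatives by $\chi_k+\dd(s\psi_k)$ and $\chi^k+\dd(s\psi^k)$. This gives a closed kernel $\Pi(s)=\Pi_0+\dd\Psi$, where $\Psi=\int_0^s\iota_{\partial_s}\Pi$ is regular. Let $\tilde\rho$ be a kernel with diagonal part $\rho$, and put
\[
 \eta'=\eta_0+\dd(s\tilde\rho)-\Psi .
\]
Then $\dd\eta'=-\Pi(s)$, and $\eta_1-\eta'_{s=1}$ is a closed regular kernel of degree $d-1$. Adding $\sum_lm_k^l\chi_l$ to $\psi_k$ changes its class by $\sum\pm m_k^l\,[\chi_l]\otimes[\chi^k]$. Every class of degree $d-1$ has this form. We can therefore arrange that $\eta_1-\eta'_{s=1}=\dd\zeta$ with $\zeta$ regular. The required path is $\eta(s)=\eta'+\dd(s\zeta)$, with $\theta(s)=\eta(s)|-\kappa(s)$.
\end{proof}

\section{Spaces of states and the modified quantum master equation}\label{states}

\subsection{The free theory}\label{free}

For a stratum $S$, let $\cO_S$ be obtained from $\cO$ by setting $\alpha=0$ if $S$ lies in an $\bA$-face, and $\beta=0$ if $S$ lies in a $\bB$-face. A \emph{chain} is a finite sum of tame forms on faces of the spaces $C(\bS)$, with values in $\bigotimes_i\cO_{S_i}$, modulo renumbering of the points. The whole space counts as a face, and the empty family is allowed. The tensor factors are called \emph{labels}.

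We regard chains as currents, so that $\dd$ includes the boundary terms. For a local datum $\kappa$, put
\[
 \nabla=\dd+\sum_i\nu(x_i)D_{ii}.
\]
The second term is odd and $\dd\nu=0$, so $\nabla^2=0$. We impose two relations.

\begin{itemize}
\item[(R1)] \emph{Collapse.} A chain $c$ supported on the hypersurface $(J,U)$ equals the pushforward to $C(\bS/J)$ of $\mult(wc)$, where
\[
 w=\exp\sum_{i\ne j\in J}\kappa_{ij}D_{ij}.
\]
The map $\mult$ multiplies the labels of $J$ and projects to $\cO_U$.
\item[(R2)] \emph{Unit.} A chain in which some point has label $1$ equals its pushforward under the map that forgets this point.
\end{itemize}

Both pushforwards are chains, by Lemma~\ref{tame}(iii) applied to faces. A chain is \emph{reduced} if its forms live on the whole spaces $C(\bS)$ and its labels have no constant term.

\begin{lemma}\label{normal}
The differential $\nabla$ descends to the quotient by (R1) and (R2). Each class contains exactly one reduced chain.
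\end{lemma}

\begin{proof}
Pushforward of currents commutes with $\dd$, which settles (R2). For (R1), we have $\dd w=-\nu\sum_{i\ne j}D_{ij}\,w$. If $U\not\subset\partial M$, then $D\circ\mult=\mult\circ\sum_{i,j\in J}D_{ij}$. The terms with $i\ne j$ cancel, and $\nabla\,\mult(wc)=\mult(w\nabla c)$. If $U\subset\partial M$, the same identity holds because $\nu$ vanishes on $U$.

Let $c$ live on a face. Group the points by their position in $M$ at a generic point of that face. Apply $\exp(\kappa_{ij}D_{ij})$ for all $i\ne j$ in the same group, multiply the labels in each group, and push forward to the configuration space of the groups. Then split off the constant terms of the labels and integrate out the points that carry them. This defines a projection onto reduced chains.

The projection is unchanged if (R1) is applied first. Indeed, pushforwards compose. Moreover, for $i\in J$ and $j\notin J$ in the same group, $\kappa_{ij}$ and $\kappa_{ji}$ are pulled back from the merged point and $x_j$, since kernels are regular in each variable. The projection is also unchanged by (R2), since a label $1$ is not contracted with anything. So it kills the relations. It can be computed by applying the relations repeatedly, which proves the second claim.
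\end{proof}

From now on chains are taken modulo the relations. For a gauge with local datum $\kappa$, the free correlator is
\begin{equation}\label{W}
 W(c)=\int\mathrm{ev}\circ\exp\Big(\sum_{i\ne j}\eta(x_i,x_j)D_{ij}+\sum_i\theta(x_i)D_{ii}\Big)c\ \in\Fun(\cV).
\end{equation}
Expanding the exponential gives a finite sum over Feynman graphs with tame integrands.

\begin{lemma}\label{ward}
The map $W$ respects the relations, and $(\delta+\hbar\Delta)W=W\nabla$.
\end{lemma}

\begin{proof}
Relation (R2) is Fubini's theorem. On the hypersurface $(J,U)$, the part of the exponent in \eqref{W} internal to $J$ is
\[
 \sum_{i\ne j\in J}\kappa_{ij}D_{ij}+\theta\sum_{i,j\in J}D_{ij}.
\]
This gives $w$ and the tadpole of the merged point. The residual fields, and the propagators to other points, depend only on the merged point. By the boundary conditions they ignore the variables that are set to zero in $\cO_U$. This proves (R1).

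Apply $\dd+\delta+\hbar\Delta$ to the integrand. By \eqref{gaugeeq} and \eqref{laplace}, the terms containing $D_{ij}$ with $i\ne j$ cancel. What remains is the integrand for $\dd c+\sum_i(\dd\theta+\Pi|)(x_i)D_{ii}c=\nabla c$. The integral of an exact current is zero.
\end{proof}

\subsection{The interaction}\label{interaction}

Put $I=\ee^{\vartheta D}\Theta$ on the top strata. This is a one-point chain of degree zero.

\begin{lemma}\label{bulk}
As a form, $(\dd+\nu D)I=0$. For each $k\ge2$, the collapse of $k$ points labelled $I$ inside a top stratum contributes zero.
\end{lemma}

This follows from the usual vanishing lemmas; see Appendix~\ref{appbulk}.

Let $\cC(\Gamma)$ be the module of reduced chains with all points on the skeleton. For $c\in\cC(\Gamma)$, define $c\,\ee^{I/\hbar}$ by adding $k$ points on the top strata, multiplying the pullback of $c$ by $I(y_1)\cdots I(y_k)/(k!\,\hbar^k)$, and summing over $k$. The \emph{partition function} is
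\[
 Z(c)=W(c\,\ee^{I/\hbar}).
\]

\begin{proposition}\label{mQME}
There is a differential $\bD$ on $\cC(\Gamma)$ with $\nabla(c\,\ee^{I/\hbar})=(\bD c)\,\ee^{I/\hbar}$. It depends on the gauge only through $\kappa$ over $\Gamma$, and $(\delta+\hbar\Delta)Z=Z\circ\bD$.
\end{proposition}

\begin{proof}
Expand $\nabla(c\,\ee^{I/\hbar})$ into interior terms and one term for each cluster. A cluster in a top stratum consists of interaction points. These clusters contribute zero by Lemma~\ref{bulk}, and so do the interior terms acting on $I$.

A cluster on $\Gamma$ contains some points of $c$, possibly none, and $k\ge0$ interaction points. The other interaction points are spectators in both (R1) and (R2), and they sum to $\ee^{I/\hbar}$ again. So the formula holds if we define $\bD c$ as the interior part of $\nabla c$ plus all these collapses, weighted by $1/(k!\,\hbar^k)$. The boundary values of $\vartheta$ that enter are determined by $\kappa$ over $\Gamma$.

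The map $c\mapsto c\,\ee^{I/\hbar}$ is injective, since it is the inclusion modulo $\varepsilon$. Hence $\bD^2=0$. The last claim follows from Lemma~\ref{ward}.
\end{proof}

\subsection{Sources}

A \emph{source} is a one-point chain $\lambda=\sum_{S\subset\Gamma}\lambda_S$ of degree zero, where $\lambda_S$ is a tame form on $C(S)$ with values in $\cO_S[\hbar]$. Its coefficients lie in the maximal ideal of a ring of power series in $\varepsilon$ and finitely many auxiliary graded variables. We define $\ee^{\lambda/\hbar}$ in the same way as $\ee^{I/\hbar}$. The one exception is a stratum of dimension zero, which carries a single point with label $\exp(\lambda_S/\hbar)$.

\begin{remark}
Take $\lambda=\langle\beta,\bA\rangle$ on the $\bA$-faces and $\lambda=\langle\bB,\alpha\rangle$ on the $\bB$-faces. Then $Z(\ee^{\lambda/\hbar})$ is the usual state, as a functional of the boundary fields. Sources of higher polynomial degree are the composite fields of \cite{CMR}. For $d=2$, two linear sources can collapse at a junction $x$ of an $\bA$-arc and a $\bB$-arc. This produces the term $\pm\langle\bB_x,\bA_x\rangle$ in $\Omega$, which appears in \cite{IM} and is credited there to Cattaneo.
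\end{remark}

\begin{lemma}\label{sources}
For a source $\lambda$, we have $\bD\,\ee^{\lambda/\hbar}=\hbar^{-1}q(\lambda)\,\ee^{\lambda/\hbar}$. Here $q(\lambda)$ is a one-point chain without negative powers of $\hbar$. Its germ at a point of $\Gamma$ depends only on the germs of $\lambda$, $\Theta$, $\omega$ and $\kappa$ there.
\end{lemma}

\begin{proof}
The points outside a cluster sum to $\ee^{\lambda/\hbar}$, as before. So $\hbar^{-1}q(\lambda)$ is the interior term plus a sum over collapsing graphs. At a stratum of dimension zero, we count each differentiated factor $\lambda_S$ as a separate vertex. A vertex carries $\hbar^{-1}$ and an edge carries $\hbar$, so a connected graph has order at least $\hbar^{-1}$.

It remains to see that disconnected graphs contribute zero. Split such a graph into two parts with no edge between them. The integrand is pulled back from the product of the fibres of the two parts. By \eqref{fibredim}, this product has dimension smaller by $\dim U+1-n$, where $n\le2$ counts the parts that are a single point constrained to $U$. If $\dim U=0$, then $n=0$ by our convention on vertices. So the integral vanishes unless $\dim U=1$ and $n=2$. In that case the fibre consists of two points with opposite orientations, and they cancel.
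\end{proof}

\begin{definition}\label{equiv}
Let $Z_0,Z_1$ be chain maps from $\cC(\Gamma)$ to $(\Fun(\cV),\hbar\Delta)$. We write $Z_0\sim Z_1$ if they are the values at $s=0,1$ of a map $\tilde Z$ with two properties. First, $\tilde Z$ is a chain map into $\Fun(\cV)$-valued forms on $\bR_s$, with differential $\dd+\hbar\Delta$. Second, it has \emph{WKB form}: for every source $\lambda$, the series $\hbar\log\tilde Z(\ee^{\lambda/\hbar})$ is defined and has no negative powers of $\hbar$.
\end{definition}

Integrating $\tilde Z$ over $[0,1]$ gives a chain homotopy between $Z_0$ and $Z_1$.

\subsection{Change of gauge}

\begin{proposition}\label{transport}
A path of local data determines an isomorphism $T\colon(\cC(\Gamma),\bD_0)\to(\cC(\Gamma),\bD_1)$. It depends only on the path over $\Gamma$, and it takes exponentials of sources to exponentials of sources. For the path \eqref{path} and any minimal gauges with local data $\kappa_0,\kappa_1$, we have $Z_0\sim Z_1\circ T$.
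\end{proposition}

\begin{proof}
The preceding proofs apply unchanged when all spaces are multiplied by $\bR_s$. The differential on reduced chains then has the form
\[
 \bD=\bD_s+\dd s\,(\partial_s+B_s).
\]
Modulo $\varepsilon$, each term of $B_s$ strictly lowers the sum of the dimension of the configuration space and the polynomial degree of the labels. A term of given order in $\varepsilon$ raises this sum by a bounded amount. Hence the Dyson series for
\[
 (\partial_s+B_s)\,c(s)=0,\qquad c(0)=c,
\]
terminates at each order in $\varepsilon$. Put $Tc=c(1)$. Since $\bD^2=0$, the operator $\bD_s$ commutes with $\partial_s+B_s$. So $c\mapsto c(s)$ is a chain map into the complex over $\bR_s$, and $T$ is an isomorphism of complexes.

Lemma~\ref{sources}, applied over $\bR_s$, gives $B_s\ee^{\lambda/\hbar}=\hbar^{-1}b_s(\lambda)\ee^{\lambda/\hbar}$, with no negative powers of $\hbar$ in $b_s(\lambda)$. The term $b_s(0)$ is divisible by $\varepsilon$, and the linear part of $b_s$ is locally nilpotent modulo $\varepsilon$. Thus
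\begin{equation}\label{flow}
 \partial_s\lambda(s)=-b_s(\lambda(s))
\end{equation}
can be solved order by order in the maximal ideal. The transport of $\ee^{\lambda/\hbar}$ is $\ee^{\lambda(s)/\hbar}$.

Finally, take the path of gauges from Proposition~\ref{connect} and set $\tilde Z(c)=W(c(s)\,\ee^{I/\hbar})$. This is a chain map with endpoints $Z_0$ and $Z_1T$. Its value on $\ee^{\lambda/\hbar}$ is $W(\ee^{(\lambda(s)+I)/\hbar})$, which is the exponential of the sum over connected graphs. It therefore has WKB form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $m=0$, so that $\Gamma=\partial M$. Apply Propositions \ref{localdata}, \ref{connect}, \ref{mQME} and \ref{transport}, choosing $(\rho,\xi)$ first near $\partial M$.
\end{proof}

\section{Gluing}\label{secgluing}

\subsection{Gluing propagators}\label{glueprop}

Let $N=N_m$ be the last cut and $M_\pm=\{\pm t_m\ge0\}$. Both halves are polarized manifolds with $m-1$ cuts. Suppose that they have gauges, not necessarily minimal. Let $r$ denote restriction to $N$.

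Apply Stokes' theorem as in \eqref{homotopy} to regular forms on $M_-$ that vanish on all $\bA$-faces except $N$. There is now a boundary term on $N$, and likewise for $p_-$:
\begin{equation}\label{green}
 \dd K_-+K_-\dd=1-i_-p_--Pr,\qquad p_-\dd-\dd p_-=\ell r .
\end{equation}
The operator $P$ has kernel $\pm\eta_-(x,z)$ with $z\in N$. The map $\ell$ is integration over $N$ against the forms $\pm\chi_-^k$. The map $r$ is surjective, and $K_-$ and $i_-$ take values in regular forms that vanish on $N$. So \eqref{green} shows that $P$ produces regular forms and that $rP=1$. Taking commutators with $\dd$ gives
\begin{equation}\label{dP}
 \dd P-P\dd=i_-\ell,\qquad\dd\ell+\ell\dd=0 .
\end{equation}
Exchanging the roles of the two variables gives an operator $P'$ from forms on $N$ that vanish on the $\bB$-faces of $M$ to regular forms on $M_+$. Its kernel is $\pm\eta_+(z,y)$, and $rP'=1$.

Put $H=H_-\oplus H_+$, write forms on $M$ as pairs $(\phi_-,\phi_+)$, and define
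\begin{equation}\label{matrices}
\begin{aligned}
 \dd_H&=\begin{pmatrix}\dd&\ell ri_+\\0&\dd\end{pmatrix},&
 i&=\begin{pmatrix}i_-&Pri_+\\0&i_+\end{pmatrix},\\
 p&=\begin{pmatrix}p_-&-\ell rK_+\\0&p_+\end{pmatrix},&
 K&=\begin{pmatrix}K_-&PrK_+\\0&K_+\end{pmatrix}.
\end{aligned}
\end{equation}
Let $\theta$ equal $\theta_\pm$ on $M_\pm$. It is regular, since both pieces vanish on $N$.

\begin{proposition}\label{glued}
These formulas define a gauge on $M$ with its $m$ cuts. Its local datum over a point depends only on $\kappa_-$ and $\kappa_+$ near that point.
\end{proposition}

\begin{proof}
\emph{The algebraic identities.} Since $rP=1$, both $i$ and $K$ take values in $\cE_\bA(M)$. By \eqref{dP}, $\dd_H^2=0$ and $\dd i=i\dd_H$. The exact sequence
\[
 0\to\cE_\bA(M_-)\to\cE_\bA(M)\to\cE_\bA(M_+)\to0
\]
and the five lemma show that $i$ is a quasi-isomorphism. For $\phi\in\cE_\bA(M)$, the first component of $(p\dd-\dd_Hp)\phi$ is
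\[
 \ell r\phi-\ell r(K_+\dd+\dd K_++i_+p_+)\phi_+=0 .
\]
The first component of $(\dd K+K\dd)\phi$ is
\[
 \phi_--i_-p_-\phi_--Pr\phi+i_-\ell rK_+\phi_++Pr(\phi_+-i_+p_+\phi_+)=(\phi-ip\phi)_- .
\]
The second components are the given identities on $M_+$. So $p$ is a chain map and \eqref{homotopy} holds.

\emph{The kernel.} Set $\eta=\eta_\pm$ if both points lie in $M_\pm$, and $\eta=0$ if $x\in M_+$ and $y\in M_-$. By the boundary conditions, these rules agree when a point lies on $N$. In the remaining case, $x\in S\subset M_-$ and $y\in T\subset M_+$, with neither stratum in $N$. There
\begin{equation}\label{conv}
 \eta(x,y)=\pm\int_{z\in N}\eta_-(x,z)\,\eta_+(z,y).
\end{equation}
This is a sum of fibre integrals along the maps $C(S,N',T)\to C(S,T)$, where $N'$ runs over the strata of dimension $d-1$ in $N$. It is tame by Lemma~\ref{tame}(iii).

We check regularity in each variable. If a point tends to a stratum outside $N$, no cluster there contains $z$, and Lemma~\ref{tame}(iii) gives the claim. If $x$ tends to a stratum in $N$, the limit is $\eta_+(x,y)$, because $rP=1$. As a form in $y$, \eqref{conv} is $\pm P'$ applied to $\eta_-(x,\cdot)|_N$. So its limit on any stratum in $N$ is $\pm\eta_-(x,y)$, with a sign that does not depend on the stratum. A nonzero jump across $N$ would leave, by Stokes' theorem, an extra term depending on $r\phi$ in \eqref{homotopy}. Hence the limit is $\eta_-(x,y)$.

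The same argument, applied to $p\dd=\dd_Hp$, shows that $p$ is given by forms in $\cE_\bB(M)$. Now \eqref{homotopy} gives $\dd\eta=-\Pi$.

\emph{The local datum.} Restrict \eqref{conv} to the hypersurface $(\{x,y\},U)$ with $U\subset N$. Two hypersurfaces lie above it. On $(\{x,y\},U)$ the integrand vanishes, since $N$ is an $\bA$-face of $M_-$. On $(\{x,y,z\},U)$ we obtain the fibre integral of $\pm\kappa_-(x,z)\kappa_+(z,y)$, since $\theta_\pm$ vanish on $N$. All other components of $\kappa=\eta|-\theta$ equal $\kappa_\pm$ or zero. Finally, $\dd\kappa=-\Pi|-\dd\theta$ is regular.
\end{proof}

\subsection{The Fourier pairing}

Normalize the vertex $\tau_N=\int_N\langle\beta,\alpha\rangle$ so that contracting $\alpha(x)$ in $M_-$ with $\hbar^{-1}\int_N\langle\beta,\bA\rangle$ gives $(P\bA)(x)$. Consider the product of the correlators on $M_-$ and $M_+$, with $\ee^{\tau_N/\hbar}$ inserted. At points of $N$, the variable $\beta$ belongs to $M_-$ and $\alpha$ belongs to $M_+$.

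No propagator joins two points of $N$. So each of the two legs of a vertex $\tau_N$ either is contracted with a label off $N$ or is evaluated on a residual field. This gives four cases.
\begin{itemize}
\item Both legs are contracted. We obtain an edge with propagator $PrK_+$.
\item Only the leg $\beta$ is contracted. The field $\mathsf a_+$ is extended to $M_-$ by $Pr$.
\item Only the leg $\alpha$ is contracted. The field $\mathsf b_-$ is extended to $M_+$ by $P'r$.
\item Neither is contracted. These vertices sum to $\ee^{Q_N/\hbar}$, where $Q_N=\int_N\langle\mathsf b_-,\mathsf a_+\rangle$ is the Hamiltonian of $\ell ri_+$.
\end{itemize}
These are the off-diagonal entries of $K$, $i$, $p$ and $\dd_H$ in \eqref{matrices}. Hence the product equals $\ee^{Q_N/\hbar}$ times the integrand of \eqref{W} in the glued gauge. This is an identity of forms on open configuration spaces, so it can be iterated.

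Start with minimal gauges on the chambers and glue along $N_1,\dots,N_m$ in turn. We obtain a gauge on $M$ with its cuts, whose partition function $Z^{\rm gl}$ satisfies
\begin{equation}\label{fourier}
 \Big\langle\bigotimes_\sigma Z_{M_\sigma},\ \ee^{\tau/\hbar}c\Big\rangle=\ee^{Q/\hbar}\,Z^{\rm gl}(c),\qquad c\in\cC(\Gamma).
\end{equation}
Here $Q$, the sum of the terms $Q_N$ over all steps, is the quadratic Hamiltonian of $\delta$. On the left we have used Fubini's theorem to integrate first over the interaction points of each chamber. The result is the tame form on boundary configurations that represents $Z_{M_\sigma}$.

Choose a contraction $(i_0,p_0,h)$ of $H$ onto its cohomology, with $\dd h+h\dd=1-i_0p_0$. Then $(ii_0,\ p_0p,\ K+ihp)$ is a minimal gauge. We add the diagonal part of the regular kernel $ihp$ to $\theta$, so that the local datum does not change. By \eqref{W}, the new partition function $Z^{\rm min}$ is obtained from $Z^{\rm gl}$ by contracting residual fields with $h$ and restricting to cohomology. This is Wick's formula for the normalized BV pushforward $\cP$ with Gaussian weight $\ee^{Q/\hbar}$. Thus
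\begin{equation}\label{pushforward}
 \cP\Big\langle\bigotimes_\sigma Z_{M_\sigma},\ \ee^{\tau/\hbar}c\Big\rangle=Z^{\rm min}(c).
\end{equation}

\subsection{Removing the defect}

By (C3), a gauge on $M$ without cuts pulls back to a gauge on $M$ with cuts. A reduced chain pulls back as well, once each of its strata is subdivided into strata of the same dimension. Denote this map by $\mathcal R$.

\begin{lemma}\label{refine}
The map $\mathcal R\colon\cC(\partial M)\to\cC(\Gamma)$ is a chain map. It preserves partition functions and exponentials of sources.
\end{lemma}

\begin{proof}
Subdivision does not change integrals, and it commutes with adding interaction points and with forming exponentials. It remains to check that it commutes with $\nabla$. Consider a new cluster $(J,U')$, and let $U$ be the old stratum whose interior contains that of $U'$.

If $\dim U'=\dim U$, the hypersurface is a piece of the old hypersurface $(J,U)$. These pieces give the pullback of the old boundary term. If $J$ is one point that crosses a cut of codimension one in its own stratum, the hypersurface occurs twice, with opposite orientations.

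In all other cases, erasing the cuts maps the hypersurface into a locus of codimension at least two. The integrand is pulled back from this locus, and the collapse map factors through it. So the fibre integral vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
On $M$ with its cuts we have two minimal gauges: the pullback of the given gauge on $M$, and the minimal glued gauge. Let $\kappa_0$ and $\kappa_1$ be their local data. Choose the path \eqref{path} first near $\Gamma$, and extend it by Proposition~\ref{localdata}(ii). Put $\cG=T\circ\mathcal R$. Lemma~\ref{refine} and Proposition~\ref{transport} give $Z_M\sim Z^{\rm min}\circ\cG$. By \eqref{pushforward}, this is \eqref{gluing}.

By Proposition~\ref{glued}, $\kappa_1$ is determined locally by the local data of the chambers. The map $T$ uses only the path over $\Gamma$. So the same $\cG$ serves for all manifolds, interactions and gauges with the given germs along $\Gamma$. It preserves exponentials of sources because $T$ and $\mathcal R$ do. For closed $M$, we have $\cG(1)=\ee^{\lambda(1)/\hbar}$, where $\lambda(s)$ solves \eqref{flow} with $\lambda(0)=0$.
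\end{proof}

\begin{remark}
The corrections are also local along $\Gamma$, because \eqref{flow} is a local equation. Suppose that the manifold or the cuts are modified away from a closed set. By Proposition~\ref{localdata}(ii), the path can be kept near that set, and then so are the forms $\lambda_S$. The path is independent of the target and of $\Theta$, so the same graph weights serve for all theories of a given dimension.
\end{remark}

\section{Corner algebras}\label{corners}

In this section there are no cuts.

\subsection{Any dimension}

A \emph{factorization algebra} assigns complexes to open sets and compatible products to disjoint families of open sets. The product for a disjoint union must be a quasi-isomorphism. Descent must hold for \emph{Weiss covers}, meaning covers in which every finite set lies in some member. We use two standard facts.
\begin{itemize}
\item A locally constant factorization algebra on $\bR^n$ is an $E_n$-algebra \cite[\S5.4.5]{Lur}.
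\item Let a factorization algebra on $[0,1]$ be constructible for the stratification by endpoints. Its value on $(0,1)$ is an $E_1$-algebra, its values on $[0,1)$ and $(0,1]$ are a right and a left module, and its value on $[0,1]$ is their derived tensor product \cite{Gin,Mat,AFT}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T3}(a)]
For open $U\subset\partial M$, let $C(\bS)_U$ be the open set of configurations lying in $U$. Let $\cC(U)$ consist of the reduced chains with compact support in these sets. The clusters containing no point of $c$ contribute $\pm c\cdot\bD1=0$ to $\bD c$. All other terms preserve supports. So $\cC(U)$ is a subcomplex. No cluster contains points of two chains with disjoint supports, so their product obeys the Leibniz rule.

Work modulo $\varepsilon^n$. Filter by powers of $\varepsilon$, and then by the dimension of configuration spaces. The associated graded differential is the de Rham differential. By Lemma~\ref{tame}(ii), its cohomology is the sum of the groups $H_c^\bullet(C(\bS)_U)$, tensored with labels, modulo renumbering. Three properties follow on the graded level, and hence for $\cC$.
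\begin{itemize}
\item The product for a disjoint union is a quasi-isomorphism, by the K\"unneth formula.
\item A Weiss cover of $U$ induces an open cover of every $C(\bS)_U$. Partitions of unity then give descent.
\item An inclusion that is a stratified isotopy equivalence induces a quasi-isomorphism. Indeed, $H_c^\bullet(C(\bS)_U)$ is the homology of $C(\bS)_U$ relative to its boundary, which is invariant under such inclusions.
\end{itemize}
Thus $\cC$ is a constructible factorization algebra. Push it forward along the map $\partial M\to[0,1]$ that is the collar coordinate near $\gamma$ and is constant on each side of the collar. This gives \eqref{tensor}. Pushing forward along $\gamma\times\bR^{k-1}\to\bR^{k-1}$ gives the $E_{k-1}$-algebra.

Finally, let $\varepsilon=0$ and let $U$ lie inside a $\bB$-face; the other case is symmetric. The labels are polynomials in $\alpha$, so there are no contractions. Send a chain $c$ to the functional $\mathsf A\mapsto\int c(\mathsf A(x_1),\dots,\mathsf A(x_n))$. This is a multiplicative chain map to the polynomial functionals with compactly supported distributional kernels. The target satisfies Weiss descent, and its cohomology is the polynomial algebra on the zero modes of $\mathsf A$ on $U$.

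If $U\cong\bR^{d-1}$ and there are at least two points, $C(\bS)_U$ has a factor $[0,\infty)$, the overall scale. So its compactly supported cohomology vanishes. The configurations with at most one point give $\bC[\alpha]$. Our map is therefore a quasi-isomorphism on disjoint unions of balls. Disjoint unions of geodesically convex sets form a Weiss cover that is closed under intersections. Hence the map is a quasi-isomorphism for every $U$.
\end{proof}

\begin{remark}
The deformation starts with the expected $P_\infty$ structure. Modulo $\hbar$ and terms quadratic in $\Theta$, a graph collapsing inside a face has one bulk vertex, joined by single edges to $n$ boundary points. Each edge integrates to $\pm1$; this is the identity $rP=1$ or $rP'=1$ of Section~\ref{glueprop}. The resulting operation is the derived bracket $\pm\{\cdots\{\Theta,f_1\},\dots,f_n\}$, restricted to the boundary Lagrangian.
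\end{remark}

\begin{remark}
$BF$ theory with only $\bA$-faces is anomaly-free in every dimension. Indeed, $k$ vertices have $2k$ legs $\alpha$, all of which must be contracted, but only $k$ legs $\beta$. So is the Poisson sigma model when the boundary observables are functions on the Poisson manifold, since there are then no chains of degree $1$.
\end{remark}

\subsection{Surfaces}

We recall Kontsevich's construction \cite{K2}, in the graded form of \cite{CF}. Take a self-commuting polyvector field on a graded vector space, divisible by a formal parameter. Consider graphs with copies of this field at points of the upper half-plane and with $n$ functions at points of the real line. Assign to an edge from $x$ to $y$ the form
\begin{equation}\label{angle}
 \frac1{2\pi}\,\dd\arg\frac{y-x}{y-\bar x},
\end{equation}
and integrate over configurations modulo real translations and dilations. The sums over graphs are the $n$-ary operations of a unital, possibly curved, $A_\infty$ algebra.

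\begin{proof}[Proof of Theorem~\ref{T3}(b)]
Near a boundary point, use a flat complex coordinate, and let $G$ be the group generated by the reflections in the arcs through that point. Let $\chi$ be the character of $G$ that is $-1$ on reflections in $\bA$-arcs and $+1$ on reflections in $\bB$-arcs. The form
\[
 \frac1{2\pi}\sum_{g\in G}\chi(g)\,\dd\arg(y-gx)
\]
is closed and smooth on the compactified configuration spaces. Its terms cancel in pairs when $x$ is on an $\bA$-arc or $y$ is on a $\bB$-arc. Its diagonal part in the bulk is $\omega+\vartheta$. Here $\vartheta=0$ along the arcs, and $\vartheta=\pm\frac1{2\pi}\dd\arg x$ near a junction at the origin. Cutting off $\vartheta$ gives a local datum. Over an $\bA$-arc it equals \eqref{angle}, and over a $\bB$-arc it equals \eqref{angle} with $x$ and $y$ exchanged.

Only the $0$-form component of $\Theta$ survives on the boundary, and it is constant there. The collapses on an $\bA$-arc are therefore Kontsevich's operations on $\bC[\beta]$, for the polyvector field $\hbar^{-1}\Theta$ with $\alpha$ replaced by $\hbar\,\partial/\partial\beta$. On a $\bB$-arc they are his operations on $\bC[\alpha]$, with the roles exchanged. Call these algebras $\cA_j$, where $j$ numbers the arcs of a boundary circle.

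Collapses at the junction $x_j$ between consecutive arcs give operations
\[
 \cA_{j-1}^{\otimes k}\otimes\cO_{x_j}\otimes\cA_j^{\otimes l}\longrightarrow\cO_{x_j}.
\]
Apply Stokes' theorem on the fibre over $x_j$. Clusters in the bulk contribute zero, by Lemma~\ref{bulk}. Clusters on the two arcs and at $x_j$ give the $A_\infty$ bimodule relations. For arcs of opposite kinds, $\cO_{x_j}$ has rank one; compare the Koszul bimodule of \cite{CFFR}.

All these weights are constants. Hence the reduced chains whose coefficients are locally constant functions form a subcomplex. On an arc, a merged point with constant label contributes zero, since (R2) integrates a function over a one-dimensional fibre. So the subcomplex is
\[
 \bigotimes_j\Big(\cO_{x_j}\otimes\bigoplus_{n\ge0}\big((\cA_j/\text{constants})[1]\big)^{\otimes n}\Big),
\]
with the differential of the normalized cyclic bar construction. Every component of a configuration space of points on arcs is contractible. The filtration used in part (a) then shows that the inclusion of this subcomplex is a quasi-isomorphism modulo $\varepsilon$. Both complexes are $\varepsilon$-complete and torsion-free, so it is a quasi-isomorphism.
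\end{proof}

An arc plays the role of a thickened corner $\gamma\times\bR$. A neighbourhood of a junction is an interval running between two such corners. So corners get algebras and intervals get bimodules, as predicted in \cite{IM}. By Theorem~\ref{T1}, any other local datum gives an isomorphic boundary complex.

\appendix

\section{Proof of Lemma~\ref{tame}}\label{apptame}

Write $\iota_a$ for contraction with $\partial/\partial u_a$.

(i) Products of tame forms are tame. So are differentials, because $\iota_a\dd\phi=\partial\phi/\partial u_a-\dd\iota_a\phi$. Smooth forms are tame, since $\dd r_a=-r_a\dd u_a$. A $b$-map has the form $u'_b=\sum_an_{ba}u_a+g_b(r,y)$, $y'=g(r,y)$, with $n_{ba}\ge0$ and $g_b,g$ smooth. It sends $\partial/\partial u_a$ to $\sum_bn_{ba}\,\partial/\partial u'_b+O(r_a)$. If $n_{ba}>0$, decay in $u'_b$ implies decay in $u_a$. So pullback preserves tameness, and in particular the definition is independent of the chart.

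The restriction to $r_a=0$ is the limit as $u_a\to\infty$. It exists with all derivatives and contains no $\dd u_a$. The coefficient of a top-degree form decays exponentially in each $u_a$. Taking the geometric mean of these bounds shows that it is integrable. Stokes' theorem follows by truncating the $u_a$ and passing to the limit.

(ii) In a chart, extend compatible forms by inclusion-exclusion, pulling back along the projections onto faces. Then use a partition of unity. The operator $\phi\mapsto-\int_{u_a}^\infty\iota_a\phi$ is a homotopy between the identity and restriction to $r_a=0$. It preserves tameness and vanishing on hypersurfaces. Applying it to each $a$ reduces the claim to the ordinary Poincar\'e lemma.

(iii) By a partition of unity, we may work in one chart. For a coordinate projection, the integrand decays exponentially in each forgotten $u_a$. Taking geometric means again, this can be combined with decay in any other variable. Dominated convergence gives the claim.

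It remains to treat $(u_1,u_2)\mapsto u=u_1+u_2$ on the quadrant $u_1,u_2\ge0$. Write
\[
 \phi=\phi_1+\phi_2-\phi_{12}+\phi' .
\]
Here $\phi_1$, $\phi_2$ and $\phi_{12}$ are the pullbacks of the limits as $u_2\to\infty$, as $u_1\to\infty$, and as both tend to infinity. The remainder $\phi'$ decays exponentially in both variables, so its fibre integral is $O((1+u)\ee^{-cu})$ for some $c>0$. The fibre integral of $\phi_{12}$ is zero. That of $\phi_1$ is $\pm\int_0^u\iota_1\phi_1$. It contains no $\dd u$ and converges exponentially to the integral over the hypersurface $u_2=\infty$. The same holds for $\phi_2$. All estimates hold with derivatives, and they combine with decay in the other variables as before. \qed

\section{Proof of Proposition~\ref{localdata}}\label{applocal}

Let $F_\bA$ be the constant sheaf $\bC$ on the complement of the $\bA$-faces, extended by zero. Define $F_\bB$ likewise, and put $F=F_\bA\boxtimes F_\bB$. Let $\cK^{\rm reg}\subset\cK$ be the sheaves of regular kernels and of kernels on $M\times M$. They are fine.

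\emph{Step 1: regular forms and regular kernels.} Filter $\cE_\bA$ by requiring vanishing on all strata below a given dimension. By the extension property in Lemma~\ref{tame}(ii), the graded pieces are the tame forms on the spaces $C(S)$ that vanish on the whole boundary. Such a piece resolves the constant sheaf on $\operatorname{int}S$, extended by zero. So $\cE_\bA$ resolves $F_\bA$, and similarly for $\cE_\bB$.

For regular kernels, stratify $M\times M$ by the diagonals of the open strata and by the products of open strata with the diagonal removed. Their compactifications are the spaces $C(U)$ and $C(S,T)$. A regular kernel is exactly a compatible family of tame forms on these, with the given vanishing conditions. The same filtration shows that $\cK^{\rm reg}$ resolves $F$. This proves (i).

\emph{Step 2: all kernels.} Filter $\cK$ by $\dim S+\dim T$. A graded piece consists of the tame forms on $C(S,T)$ that vanish on the one-point hypersurfaces. There is no condition on the two-point hypersurfaces. By Lemma~\ref{tame}(ii), deleting these hypersurfaces does not change the cohomology over any open set. Off the diagonal, $\cK=\cK^{\rm reg}$. Hence the sections of $\cK$ over an open set compute the cohomology of $F$ on that set minus the diagonal.

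The quotient $\cL=\cK/\cK^{\rm reg}$ is a complex of fine sheaves on the diagonal $M$. It consists of diagonal parts modulo regular forms. For open $U\subset M$ we obtain
\[
 H^k(\cL(U))=H^{k+1}_{\rm diag}(U\times U;F),
\]
the cohomology with support on the diagonal.

\emph{Step 3: the local computation.} Let $U$ be a coordinate box. By the K\"unneth formula, the right-hand side is a tensor product of $d$ one-dimensional answers. For an open interval, the complement of the diagonal has two components, so the answer is $\bC$ in degree $1$.

For a half-open interval, $F$ vanishes on exactly one of the two boundary edges of the square. Its cohomology on the square is zero. After the diagonal is removed, the triangle containing that edge contributes zero and the other triangle contributes $\bC$. The answer is again $\bC$ in degree $1$. It restricts isomorphically to subintervals.

Thus the only cohomology sheaf of $\cL$ is $\bC$, in degree $d-1$. Over a top stratum, it is detected by the integral over the sphere.

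\emph{Step 4: fixing the bulk singularity.} Let $\cL^{\rm top}$ be the complex of tame forms on the sphere bundles over the spaces $C(S)$, for top strata $S$, modulo pullbacks from the base. Restriction $\cL\to\cL^{\rm top}$ is surjective, since these sphere bundles do not meet the one-point hypersurfaces. Let $\cL^0$ be its kernel.

Over a small box, $\cL^{\rm top}$ has cohomology only in degree $d-1$, with one copy of $\bC$ for each adjacent top stratum. By Step 3, the cohomology of $\cL$ embeds in it diagonally. The long exact sequence shows that the cohomology sheaves of $\cL^0$ vanish in degrees $\le d-1$. Since $\cL^0$ is fine,
\begin{equation}\label{vanishing}
 H^k(\cL^0(U))=0\qquad\text{for $k\le d-1$ and every open $U\subset M$.}
\end{equation}

By Step 3, $\cL$ has a global cocycle of degree $d-1$ with sphere integral $1$. Its image in $\cL^{\rm top}$ differs from $\omega$ by a coboundary. Lift a primitive of this coboundary to $\cL$ and subtract its differential. The result is a local datum.

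The difference of two local data is a cocycle of degree $d-1$ in $\cL^0$, so it is exact by \eqref{vanishing}. This gives $\rho$ and $\xi$. Suppose that another primitive is given near a closed set. By \eqref{vanishing} in degree $d-2$, the two primitives differ there by $\dd\psi+\xi'$, with $\psi$ representing a section of $\cL^0$ and $\xi'$ regular. Adding $\dd(f\psi)+f\xi'$ to $\rho$, for a cutoff function $f$, makes them agree near the closed set. \qed

\section{Proof of Lemma~\ref{bulk}}\label{appbulk}

On a top stratum, $\nu=E-\dd\vartheta$. Hence $(\dd+\nu D)I=\ee^{\vartheta D}(\dd+ED)\Theta$. This vanishes by \eqref{CME}, since $E=0$ for odd $d$. Next,
\[
 \mult\,\exp\Big(\sum_{i\ne j}(\omega_{ij}+\vartheta)D_{ij}\Big)I^{\otimes k}
 =\ee^{\vartheta D}\,\mult\,\exp\Big(\sum_{i\ne j}\omega_{ij}D_{ij}\Big)\Theta^{\otimes k}.
\]
So we need only consider graphs with $k\ge2$ vertices, no tadpoles, and the form $\omega$ on each edge. Their fibre integrals are forms on $M$, independent of any path parameter.

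For $k=2$, the graph without edges gives zero by degree. The graphs with one edge give $\{\Theta,\Theta\}=0$. A double edge gives zero: $\omega^2=0$ for even $d$, while for odd $d$ the antipodal map preserves $\omega^2$ and reverses the orientation of the fibre.

Let $d=2$ and $k\ge3$. Locally, $\omega$ is the flat angle form plus a form on the base. The integral of any product of angle forms over the fibre vanishes \cite[Lemma~6.6]{K2}.

Let $d\ge3$ and $k\ge3$. If a vertex has at most one neighbour, the integrand is pulled back from a bundle with smaller fibres. If a vertex $v$ has exactly two edges, to distinct vertices $a$ and $b$, use Kontsevich's involution $x_v\mapsto x_a+x_b-x_v$ \cite{K1}. It changes the orientation by $(-1)^d$ and the integrand by $(-1)^{d-1}$. In both cases the integral vanishes.

In all remaining cases $d\ge3$ and every vertex has at least three edges. The fibre integral then has degree at least
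\[
 \tfrac32k(d-1)-(dk-d-1)=\tfrac12k(d-3)+d+1>d,
\]
so it vanishes on $M$. \qed

\begin{thebibliography}{99}\small

\bibitem{AKSZ} M.~Alexandrov, M.~Kontsevich, A.~Schwarz and O.~Zaboronsky, \emph{The geometry of the master equation and topological quantum field theory}, Int. J. Mod. Phys. A \textbf{12} (1997).

\bibitem{AS} S.~Axelrod and I.~M.~Singer, \emph{Chern-Simons perturbation theory II}, J. Differential Geom. \textbf{39} (1994).

\bibitem{AFT} D.~Ayala, J.~Francis and H.~L.~Tanaka, \emph{Factorization homology of stratified spaces}, arXiv:1409.0848.

\bibitem{BC} R.~Bott and A.~S.~Cattaneo, \emph{Integral invariants of 3-manifolds}, J. Differential Geom. \textbf{48} (1998).

\bibitem{CFFR} D.~Calaque, G.~Felder, A.~Ferrario and C.~A.~Rossi, \emph{Bimodules and branes in deformation quantization}, Compos. Math. \textbf{147} (2011).

\bibitem{CHS} D.~Calaque, R.~Haugseng and C.~Scheimbauer, \emph{The AKSZ construction in derived algebraic geometry as an extended topological field theory}, arXiv:2108.02473.

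\bibitem{CILW} R.~Campos, N.~Idrissi, P.~Lambrechts and T.~Willwacher, \emph{Configuration spaces of manifolds with boundary}, arXiv:1802.00716.

\bibitem{CCFL} G.~Canepa, A.~S.~Cattaneo, F.~Fila-Robattino and T.~Leupp, \emph{Corner quantization of 4D $BF$ theory}, arXiv:2605.30006.

\bibitem{CF} A.~S.~Cattaneo and G.~Felder, \emph{Relative formality theorem and quantisation of coisotropic submanifolds}, Adv. Math. \textbf{208} (2007).

\bibitem{CM} A.~S.~Cattaneo and P.~Mnev, \emph{Remarks on Chern-Simons invariants}, Commun. Math. Phys. \textbf{293} (2010).

\bibitem{CMR} A.~S.~Cattaneo, P.~Mnev and N.~Reshetikhin, \emph{Perturbative quantum gauge theories on manifolds with boundary}, Commun. Math. Phys. \textbf{357} (2018).

\bibitem{CMW} A.~S.~Cattaneo, N.~Moshayedi and K.~Wernli, \emph{On the globalization of the Poisson sigma model in the BV-BFV formalism}, arXiv:1808.01832.

\bibitem{Gai} G.~Gaiffi, \emph{Models for real subspace arrangements and stratified manifolds}, Int. Math. Res. Not. (2003).

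\bibitem{Gin} G.~Ginot, \emph{Notes on factorization algebras, factorization homology and applications}, arXiv:1307.5213.

\bibitem{IM} R.~Iraso and P.~Mnev, \emph{Two-dimensional Yang-Mills theory on surfaces with corners in Batalin-Vilkovisky formalism}, Commun. Math. Phys. \textbf{370} (2019).

\bibitem{Joyce} D.~Joyce, \emph{Manifolds with analytic corners}, arXiv:1605.05913.

\bibitem{K1} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

\bibitem{K2} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003).

\bibitem{Lur} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Mar} N.~Markarian, \emph{Weyl $n$-algebras}, Commun. Math. Phys. \textbf{350} (2017).

\bibitem{Mat} T.~Matsuoka, \emph{Koszul duality for locally constant factorization algebras}, arXiv:1409.6945.

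\bibitem{Mel} R.~B.~Melrose, \emph{Calculus of conormal distributions on manifolds with corners}, Int. Math. Res. Not. (1992).

\bibitem{Mos} N.~Moshayedi, \emph{Relational surface operations and quantum sewing in the Poisson sigma model}, arXiv:2612.09892.

\bibitem{Sal} P.~Salvatore, \emph{Configuration spaces with summable labels}, in: Cohomological Methods in Homotopy Theory, Birkh\"auser, 2001.

\bibitem{Zeng} K.~Zeng, \emph{Factorization algebras and quantum groups from generalized Poisson sigma models}, arXiv:2607.09486.

\end{thebibliography}
\end{document}
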